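\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks,linktocpage=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\balpha}{\boldsymbol\alpha}
\newcommand{\bGamma}{\boldsymbol\Gamma}
\newcommand{\bk}{\mathbf k}
\newcommand{\br}{\mathbf r}
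\newcommand{\bs}{\mathbf s}
\newcommand{\id}{\mathrm{id}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Fat}{Fat}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\codim}{codim}

\title[Large Herman rings over $\Q$]{Dynamics on projective K3 surfaces:\\ large Herman rings over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give explicit K3 surfaces over $\Q$, with automorphisms over $\Q$ of
positive entropy, whose Fatou sets contain the real locus and fill a
proportion of the volume arbitrarily close to one. This volume is carried by
two Herman rings. We also show that the Picard numbers of the projective K3
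surfaces that admit a positive-entropy automorphism with a Herman ring are
exactly $2,3,\ldots,18$. Both results rest on a formula for the rotation
vector in terms of the periods of the surface.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $T$ be an automorphism of a complex K3 surface $X$. Its \emph{Fatou set}
$\Fat(T)$ is the largest open set on which the iterates $T^n$, $n\in\Z$, are
locally equicontinuous. We measure its size with the \emph{canonical volume}
\[
\vol_X\coloneqq\frac{\Omega\wedge\overline\Omega}{\int_X\Omega\wedge\overline\Omega},
\qquad 0\ne\Omega\in H^0(X,K_X).
\]
This is a $T$-invariant probability measure.

Whether positive entropy is compatible with a non-empty Fatou set is a
question from Cantat's thesis \cite{Can99}. McMullen \cite{McM02} found
Siegel disks on non-projective K3 surfaces; see \cite{Iwa25} for later
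examples. The projective case was left open in \cite{McM02} and appears again
in \cite{Can18}. Moncet \cite{Mon13} used KAM theory to put the real locus of
a rational surface inside the Fatou set of a birational map. Filip--Tosatti
\cite{FT24} found gaps in the supports of certain canonical currents on
projective K3 surfaces.

The projective question was recently settled by Cao \cite{Cao26}. He smoothed
a reducible real surface and applied Herman's theorem. The result is a
positive-entropy automorphism of a projective K3 surface with two invariant
products of annuli. His parameter comes from a degree argument, which says
nothing about the field of definition. His domains come from analytic
continuation off two real tori, with no lower bound on their volume. The
Picard number of his surface is only known to be at least $4$.

This paper addresses all three points. The first two are covered by our main
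result.

\begin{maintheorem}\label{thm:A}
For every $\varepsilon>0$, there are a projective K3 surface $X$ and an
automorphism $T$ of positive topological entropy, both defined over $\Q$, such
that
\[
\vol_X(\Fat(T))>1-\varepsilon .
\]
\end{maintheorem}

We know of no earlier positive-entropy example with non-empty Fatou set over
any number field. One cannot obtain it by approximating a real parameter,
because the parameters supplied by KAM theory do not form an open set.

Theorem~\ref{thm:A} comes from an explicit family. To describe it, we use
logarithmic coordinates. For $\br=(r_1,r_2)$ with $r_1,r_2>0$, define the
\emph{biannulus}
\[
\cA_{\br}\coloneqq\{\zeta\in\CC^2/\Z^2:\abs{\Im\zeta_1}<r_1,\ \abs{\Im\zeta_2}<r_2\}.
\]
It contains $\T^2\coloneqq\R^2/\Z^2$. For $\balpha\in\R^2$, it is preserved by
the rotation $R_{\balpha}(\zeta)\coloneqq\zeta+\balpha$.

\begin{definition}
A \emph{Herman ring} of $T$ is the image of a holomorphic embedding
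$j\colon\cA_{\br}\to X$ with $T\circ j=j\circ R_{\balpha}$, where
$1,\alpha_1,\alpha_2$ are linearly independent over $\Q$. We call $\balpha$
its \emph{rotation vector}. A vector $\balpha$ is \emph{Diophantine} if there
are $\gamma,\tau>0$ with
$\dist(\bk\cdot\balpha,\Z)\geq\gamma\abs{\bk}^{-\tau}$ for all nonzero
$\bk\in\Z^2$.
\end{definition}

Every Herman ring lies in the Fatou set.

For $c=1/m$, with $m$ a positive integer, let $X_\lambda\subset(\PP^1)^3$ be
the surface of multidegree $(2,2,2)$ given by
\begin{equation}\label{eq:surface}
\begin{split}
(x^2+2\lambda x+1)(y^2+2y+2)\,z^2&+2c\bigl(1+x^2+\lambda(1-x^2)\bigr)z\\
&=(x^2-2\lambda x+1)(y^2-2y+2).
\end{split}
\end{equation}
Let $\sigma_x,\sigma_y,\sigma_z$ exchange the two roots of this equation in the
indicated variable, and set
\[
S\coloneqq\sigma_x\circ\sigma_y\circ\sigma_z,\qquad T\coloneqq S^2 .
\]
Thus $S$ is the classical automorphism of a $(2,2,2)$ surface, as in
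\cite{McM02}.

\begin{maintheorem}\label{thm:B}
Fix $m\geq1$. For every sufficiently large integer $n$, the surface
$X=X_{1/n}$ is a smooth K3 surface over $\Q$, and $S$ and $T$ are
automorphisms over $\Q$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\textup{\textbf{Real dynamics.}} The real locus consists of two tori
$M_0$ and $M_1$, which $S$ exchanges. On each of them, $T$ is
real-analytically conjugate to $R_{\balpha}$ for a Diophantine vector
$\balpha$.
\item\textup{\textbf{Complex dynamics.}} We have
$h_{\mathrm{top}}(T)=2\log d_1$, where $d_1=8.35\ldots$ is the largest real
root of $t^4-8t^3-2t^2-8t+1$.
\item\textup{\textbf{Large biannuli.}} The conjugacies extend to disjoint
Herman rings $W_0\supset M_0$ and $W_1=S(W_0)\supset M_1$, and
\[
\vol_X(W_0\cup W_1)>1-\frac1{2m}.
\]
\end{enumerate}
\end{maintheorem}

The starting point is that the rotation vector of a Herman ring consists of
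ratios of periods of $\Omega$. So the small divisors are periods, and
transcendence theory can bound them from below. The same fact restricts the
Picard number $\rho(X)$, and the restriction is sharp.

\begin{maintheorem}\label{thm:C}
There is a complex projective K3 surface of Picard number $\rho$ with a
positive-entropy automorphism having a Herman ring if and only if
\[
2\leq\rho\leq18 .
\]
For every such $\rho$ and every $\varepsilon>0$, there is an example with two
disjoint Herman rings of total canonical volume greater than $1-\varepsilon$.
\end{maintheorem}

The Green currents and the measure of maximal entropy $\mu_T$ of \cite{Can01}
vanish on the Fatou set. Cao used this to disprove the conjecture that the
support of $\mu_T$ has full volume \cite[Conjecture~7.3]{Tos21}.
Theorem~\ref{thm:B} shows that no positive lower bound survives.

\begin{corollary}
Among automorphisms of K3 surfaces over $\Q$ with entropy $2\log d_1$, the
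supports of $\mu_T$ and of the Green currents have arbitrarily small canonical
volume.
\end{corollary}

\begin{remark}
In Theorem~\ref{thm:B}, the $S$-orbit of the rational point $(0,\infty,1)$ is
dense in $X(\R)$. No periodic point is real. Hence $T$ has no periodic point
over any number field with a real embedding.
\end{remark}

\begin{remark}
We do not compute how large $n$ must be, nor the Diophantine exponent of
$\balpha$. The surfaces in Theorem~\ref{thm:C} are not claimed to be defined
over number fields. For $\rho=19,20$, we do not exclude Fatou components
that contain no Herman ring.
\end{remark}

\medskip
\noindent\textbf{Sketch of the proof.}
As $\lambda\to0$, the surface $X_\lambda$ develops a neck, which is the product
of an elliptic curve and an annulus of modulus comparable to
$\log(1/\lambda)$. The neck carries almost all of the volume. On two large
parts of it, $T$ is close to a rotation. The limiting rotation vector consists
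of two elliptic logarithms (\S\ref{sec:neck}).

Since $T$ preserves $\Omega$, it has a mean rotation vector $\balpha(\lambda)$
there, whether or not it is linearizable. If $\balpha(\lambda)$ satisfies a
weak Diophantine condition, then Newton's method linearizes $T$. The loss of
domain does not depend on the length of the neck (\S\ref{sec:kam}). This
gives the volume bound.

It remains to check that condition at $\lambda=1/n$, uniformly in $n$. Lower
bounds for periods of general quartic surfaces are known \cite{LS23}, but they
are far too weak for this purpose. Equation \eqref{eq:surface} is designed so
that all smooth fibers of the projection to $x$ have $j$-invariant $1728$. The
periods of $X_\lambda$ are then periods of a one-form on a curve, and Baker's
method applies. It handles the frequencies larger than a power of $n$. The
smaller frequencies are handled by comparison with the limit
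(\S\ref{sec:arith}).

The plan of combining a degeneration with KAM theory is that of Cao
\cite{Cao26}, who builds on Moncet \cite{Mon13}. Degenerations of $(2,2,2)$
dynamics were also studied by Filip \cite{Fil19}. The new ingredients are the
period formula, the family \eqref{eq:surface}, and the arithmetic control of
its rotation vector. Section~\ref{sec:proofs} proves the main theorems, and
Section~\ref{sec:question} discusses metric entropy.
Appendix~\ref{app:baker} proves the transcendence estimate.

\medskip
\noindent\textbf{Notation and conventions.}
A \emph{period} of a closed form is its integral over an integral homology
class. For an integer vector $\bk$, we put $\abs\bk=\sum\abs{k_j}$. On $\CC^2$
we use the maximum norm, and $\norm{\cdot}_{\br}$ is the supremum over
$\cA_{\br}$. We write $\br-d$ for $(r_1-d,r_2-d)$. The letter $C$ denotes
positive constants that may change from line to line. In
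Sections~\ref{sec:family}--\ref{sec:proofs}, they may depend on $m$ but not on
$\lambda$.

\section{Periods and linearization}\label{sec:kam}

This section contains the two analytic tools: the period formula and a
linearization theorem on long biannuli.

\subsection{The mean rotation vector}

Let $\omega$ be a holomorphic two-form on $\cA_{\br}$ with
$\int_{\T^2}\omega\ne0$. Let $F=\id+\Delta$, where $\Delta$ is a holomorphic
map from a neighborhood of $\T^2$ to $\CC^2$. Assume that
$F(\T^2)\subset\cA_{\br}$ and $F^*\omega=\omega$. The \emph{mean rotation
vector} of $F$ is
\[
\rot(F,\omega)\coloneqq\int_{\T^2}\Delta\,\omega\Big/\int_{\T^2}\omega\ \in\CC^2 .
\]
The next proof adapts the classical duality between mean rotation and flux
\cite{Fat80}.

\begin{proposition}[Period formula]\label{prop:period}
Let $T$ be an automorphism of a K3 surface $X$ with $T^*\Omega=\Omega$. Let
$j\colon\cA_{\br}\to X$ be holomorphic, and let $F=\id+\Delta$ be as above,
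with $T\circ j=j\circ F$. Then $\int_{\T^2}\Delta_k\,j^*\Omega$ is a period of
$\Omega$ for $k=1,2$.
\end{proposition}

\begin{proof}
By symmetry, take $k=1$. Define $\Phi\colon[0,1]\times\T^2\to\cA_{\br}$ by
$\Phi(s,\zeta)=\zeta+s\Delta(\zeta)$, and put $\beta=\Phi^*j^*\Omega$. The
three-form $d\zeta_1\wedge j^*\Omega$ vanishes, so
$d\zeta_1\wedge\beta+d(s\Delta_1\beta)=0$. Stokes' theorem gives
\[
\int_{\T^2}\Delta_1\,j^*\Omega=\pm\int_{[0,1]\times\T^2}d\zeta_1\wedge\beta
=\pm\int_0^1\Bigl(\int_{Z_a}\Omega\Bigr)da .
\]
Here $Z_a$ is the image under $j\circ\Phi$ of the cylinder
$[0,1]\times\{\zeta_1=a\}$. Its boundary is $T(\ell_a)-\ell_a$ for a loop
$\ell_a$. Since $X$ is simply connected, $\ell_a$ bounds a two-chain $Y_a$.
Then $Z_a-T(Y_a)+Y_a$ is a cycle. As $T$ preserves $\Omega$, its period is
$\int_{Z_a}\Omega$. This number is continuous in $a$ and lies in a countable
set. It is therefore constant.
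\end{proof}

\begin{corollary}\label{cor:period}
Suppose that $T^*\Omega=\Omega$, and let $W=j(\cA_{\br})$ be a Herman ring with
rotation vector $\balpha$. Put $p=\int_{\T^2}j^*\Omega$. Then $p\ne0$, the
numbers $p,p\alpha_1,p\alpha_2$ are periods of $\Omega$, and
\begin{equation}\label{eq:ringvolume}
\int_W\Omega\wedge\overline\Omega=16\,r_1r_2\abs p^2 .
\end{equation}
Moreover, $\rho(X)\leq18$.
\end{corollary}

\begin{proof}
The density of $j^*\Omega$ is invariant under a minimal rotation of $\T^2$.
Hence $j^*\Omega=p\,d\zeta_1\wedge d\zeta_2$. This gives $p\neq0$ and
\eqref{eq:ringvolume}, and Proposition~\ref{prop:period} gives the periods. By
the Lefschetz $(1,1)$-theorem, the group of periods has rank $22-\rho(X)$. It
has three independent elements on the line $\R p$. It does not lie on this
line, because $[\Omega]$ and $[\overline\Omega]$ are not proportional. So its
rank is at least $4$.
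\end{proof}

\subsection{Linearization with bounded loss}

The following is a version of the theorem of Arnold, Moser, and Herman
\cite[Annexe]{Her79}. We give the proof because we need a threshold that is
independent of $\br$.

\begin{theorem}[Linearization]\label{thm:kam}
For $\gamma,K>0$ and $0<\delta\leq1$, there is $\varepsilon_*>0$ with the
following property. Let $r_1,r_2>\delta$, and let $\balpha\in\R^2$ satisfy
\begin{equation}\label{eq:weakdio}
\dist(\bk\cdot\balpha,\Z)\geq\gamma e^{-\sqrt{\abs\bk}}
\qquad\text{for }\bk\in\Z^2\setminus\{0\}.
\end{equation}
Let $\omega=\varrho\,d\zeta_1\wedge d\zeta_2$ and $F=\id+\balpha+\phi$ be
holomorphic on $\cA_{\br}$. Assume that $F^*\omega=\omega$ near $\T^2$ and that
\[
\int_{\T^2}\omega=1,\qquad\norm\varrho_{\br}\leq K,\qquad
\norm\phi_{\br}\leq\varepsilon_*,\qquad\rot(F,\omega)=\balpha .
\]
Then there is a holomorphic embedding $\Psi\colon\cA_{\br-\delta}\to\cA_{\br}$,
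homotopic to the inclusion, with $F\circ\Psi=\Psi\circ R_{\balpha}$. If $\phi$
is real on $\T^2$, then $\Psi(\T^2)=\T^2$.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1: one conjugation.}
Suppose that such data are given on $\cA_{\bs}$, with
$\norm\phi_{\bs}\leq\varepsilon$ and $\norm\varrho_{\bs}\leq2K$. Let
$0<d\leq1$ satisfy $3d<\min(s_1,s_2)$. Define
\[
h(\zeta)=\sum_{\bk\ne0}\frac{\hat\phi_{\bk}}{e^{2\pi i\bk\cdot\balpha}-1}
\,e^{2\pi i\bk\cdot\zeta},
\qquad\text{so that}\quad h\circ R_{\balpha}-h=\phi-\hat\phi_0 .
\]
On $\cA_{\bs-d}$, the $\bk$-th Fourier term of $\phi$ is at most
$\varepsilon e^{-2\pi d\abs\bk}$. Also $\sqrt{\abs\bk}\leq d\abs\bk+1/(4d)$.
Hence $h$, $Dh$, and $D\phi$ are bounded by $Q\varepsilon$ on $\cA_{\bs-d}$,
where $Q=e^{C/d}$ and $C$ depends only on $\gamma$. Assume that
\begin{equation}\label{eq:smallness}
Q\varepsilon\leq d/4 .
\end{equation}
Then $H=\id+h$ is injective on $\cA_{\bs-d}$, and its image contains
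$\cA_{\bs-2d}$ by the contraction principle. Thus
$F'=H^{-1}\circ F\circ H=\id+\balpha+\phi'$ is defined on $\cA_{\bs-3d}$. It
preserves $\omega'=H^*\omega$, and
\begin{equation}\label{eq:newerror}
\phi'=\phi\circ H+h-h\circ F'
=\hat\phi_0+(\phi\circ H-\phi)-(h\circ F'-h\circ R_{\balpha}).
\end{equation}
The first expression gives $\abs{\phi'}\leq3Q\varepsilon$. The second then gives
$\abs{\phi'-\hat\phi_0}\leq4Q^2\varepsilon^2$.

Holomorphic two-forms on a surface are closed, and the restrictions of $H$ and
$F'$ to $\T^2$ are homotopic to the inclusion. So $\int_{\T^2}\omega'=1$, and
\eqref{eq:newerror} yields
\[
\int_{\T^2}\phi'\omega'=\int_{\T^2}H^*(\phi\,\omega)+\int_{\T^2}h\,\omega'
-\int_{\T^2}F'^*(h\,\omega')=\int_{\T^2}\phi\,\omega=0 .
\]
In particular, $\rot(F',\omega')=\balpha$. The density of $\omega'$ is at most
$(1+d/4)^2\norm\varrho_{\bs}\leq4K$. It follows that
$\abs{\hat\phi_0}\leq16KQ^2\varepsilon^2$, and so
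\[
\norm{\phi'}_{\bs-3d}\leq(4+16K)Q^2\varepsilon^2 .
\]

\noindent\textbf{Step 2: iteration.}
Take $d_\nu=(\delta/9)(2/3)^\nu$, so that $3\sum_{\nu\geq0}d_\nu=\delta$. Since
$\prod(1+d_\nu/4)\leq e^{1/12}$, the densities stay below $2K$. The errors
satisfy $\varepsilon_{\nu+1}\leq e^{C_1(3/2)^\nu}\varepsilon_\nu^2$, where
$C_1=C_1(\gamma,K,\delta)$. Hence
$\varepsilon_\nu\leq(e^{2C_1}\varepsilon_*)^{2^\nu}$. For small
$\varepsilon_*$, this ensures \eqref{eq:smallness} at every step. The maps
$H_0\circ\cdots\circ H_\nu$ converge uniformly on $\cA_{\br-\delta}$ to a
conjugacy $\Psi$. It moves points by at most $\delta/12$, and
$\norm{D\Psi-I}\leq e^{1/12}-1$. So it is an embedding into $\cA_{\br}$. If
$\phi$ is real on $\T^2$, then so is every $h$.
\end{proof}

\section{The algebraic K3 family}\label{sec:family}

From now on we fix $c=1/m$ and put $D\coloneqq4+c^2$.

\subsection{The surfaces and their involutions}

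Put $b_\pm(y)=y^2\pm2y+2$, so that $b_+b_-=y^4+4$. Introduce
\[
t=\frac{1+ix}{1-ix},\qquad
u=\lambda\frac{1-x^2}{1+x^2}=\frac\lambda2(t+t^{-1}),\qquad
v=\frac{2\lambda x}{1+x^2}=\frac\lambda{2i}(t-t^{-1}).
\]
After division by $1+x^2$, equation \eqref{eq:surface} reads
\begin{equation}\label{eq:fiber}
(1+v)\,b_+z^2+2c(1+u)\,z-(1-v)\,b_-=0 .
\end{equation}
With $w=(1+v)b_+z+c(1+u)$, it becomes
\begin{equation}\label{eq:quartic}
w^2=Uy^4+V,\qquad U\coloneqq1-v^2,\qquad V\coloneqq4U+c^2(1+u)^2 .
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $\lambda\in\CC$ be small and nonzero.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The Laurent polynomial $UV$ has eight simple zeros
$t_1^{\pm1},\ldots,t_4^{\pm1}$. The numbers $p_k=\lambda t_k/2$ have distinct
nonzero limits as $\lambda\to0$.
\item The surface $X_\lambda$ is a smooth K3 surface. The maps
$\sigma_x,\sigma_y,\sigma_z$ are automorphisms, and each sends $\Omega$ to
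$-\Omega$.
\item For real $\lambda$, the real locus is the union of the two tori
$M_0=\{w>0\}$ and $M_1=\{w<0\}$. At $y=\infty$, the sign is that of $w/y^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $UV$ involves $t^{-4},\ldots,t^4$ and is invariant under
$t\mapsto1/t$. In the variable $p=\lambda t/2$, it tends to
$(1+p^2)(Dp^2+2c^2p+D)$, which has four simple nonzero roots. This proves (i).

By (i), the quadratic forms $x^2\pm2\lambda x+1$ and $1+x^2+\lambda(1-x^2)$ are
pairwise coprime. So the three coefficients of \eqref{eq:surface} as a form in
$z$ have no common zero on $\PP^1_x\times\PP^1_y$. Thus $X_\lambda$ is a finite
double cover, branched along the $(4,4)$ curve $(1+x^2)^2(Uy^4+V)=0$. A singular
point of this curve would give a multiple zero of $UV$. So $X_\lambda$ is a
smooth K3 surface. Birational self-maps of a K3 surface are automorphisms. The
three involutions have rational quotients, so they negate $\Omega$. Finally,
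(iii) holds because $U,V>0$ for real $x$.
\end{proof}

\subsection{The entropy}

\begin{proposition}\label{prop:entropy}
For small $\lambda\neq0$, we have $h_{\mathrm{top}}(S)=\log d_1$. All curves
contracted by the three projections to $\PP^1\times\PP^1$ lie in
$\{z=0\}\cup\{z=\infty\}$.
\end{proposition}

\begin{proof}
The projection forgetting $z$ is finite. The three quadratic forms in $x$ in
\eqref{eq:surface} are linearly independent. Hence the projection forgetting
$x$ contracts exactly the four lines in $\{z=0,\,b_-=0\}$ and
$\{z=\infty,\,b_+=0\}$. Let $L_x$ be their sum. In the same way, the projection
forgetting $y$ contracts the other four lines of $\{z=0\}\cup\{z=\infty\}$.
Let $L_y$ be their sum.

Let $H_x,H_y,H_z$ be the fiber classes of the coordinates. Then
$L_x+L_y=2H_z$. The nonzero intersection numbers among $H_x,H_y,L_x,L_y$ are
\[
H_xH_y=2,\qquad H_xL_x=H_yL_y=4,\qquad L_x^2=L_y^2=-8,\qquad L_xL_y=8 .
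\]
These four classes span a space of signature $(1,3)$.

The involution $\sigma_x$ fixes $H_y$, $H_z$, and each line of $L_x$. The class
$2H_y+2H_z-H_x-\sigma_x^*H_x$ is a combination of these lines. Intersecting
with each line shows that it equals $L_x$. The same argument applies to
$\sigma_y$. Thus
\[
\sigma_x^*H_x=-H_x+2H_y+L_y,\qquad\sigma_y^*H_y=-H_y+2H_x+L_x,
\]
and each of these maps fixes the other three classes. A line of $L_x$ and its
image under $\sigma_z$ form a fiber of $y$, and similarly for $L_y$. So
$\sigma_z^*$ fixes $H_x$ and $H_y$, while
\[
\sigma_z^*L_x=4H_y-L_x,\qquad\sigma_z^*L_y=4H_x-L_y .
\]
In the basis $(H_x,H_y,L_x,L_y)$, we obtain
\[
S^*=\sigma_z^*\sigma_y^*\sigma_x^*=
\begin{pmatrix}7&2&0&4\\6&3&4&0\\-2&-1&-1&0\\-1&0&0&-1\end{pmatrix}.
\]
The characteristic polynomial is $t^4-8t^3-2t^2-8t+1$, and the spectral radius
is $d_1$. The orthogonal complement in $H^{1,1}(X_\lambda,\R)$ is negative
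definite. The Gromov--Yomdin theorem finishes the proof.
\end{proof}

\section{Dynamics on the neck}\label{sec:neck}

In this section $\lambda$ is small and positive. We first compute the limiting
rotation vector. We then compare $T$ with the corresponding rotation.

\subsection{The limiting elliptic curve}

Let $E_{u,v}\subset\PP^1_y\times\PP^1_z$ be the curve \eqref{eq:fiber}. The curve
$E\coloneqq E_{0,0}$ is $w^2=y^4+D$. Take $(y,w)=(0,\sqrt D)$ as its origin, and
uniformize it by
\[
\zeta_1=\frac1\varpi\int\frac{dy}w,\qquad
\varpi\coloneqq\int_{\R}\frac{dy}{\sqrt{y^4+D}} .
\]
The automorphism $y\mapsto iy$ acts as $\zeta_1\mapsto i\zeta_1$. The period
lattice is stable under $i$ and under conjugation, and it meets $\R$ in $\Z$.
Since $E(\R)$ has two components, the lattice is $\Z[i]$. The second fixed
point $(0,-\sqrt D)$ of $i$ is $\theta\coloneqq(1+i)/2$. Hence $\sigma_z$ acts
as $\zeta_1\mapsto\theta-\zeta_1$, and $w(\zeta_1+\theta)=-w(\zeta_1)$.

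For $\abs s<\sqrt D$, the point $(y,w)=(e^{i\pi/4}(D-s^2)^{1/4},s)$ has
coordinate
\[
\frac{1+i}4\bigl(1-I(s)\bigr),\qquad
I(s)\coloneqq\frac{\sqrt2}\varpi\int_0^s(D-r^2)^{-3/4}\,dr .
\]
Indeed, the derivatives in $s$ agree. As $s$ decreases from $\sqrt D$ to
$-\sqrt D$, the point moves along the diagonal from $0$ to the next fixed
point $\theta$. This determines the constant and shows that $I(\sqrt D)=1$. Set
\[
\mu_1\coloneqq I(c),\qquad
\mu_2\coloneqq\frac{I(ic)}i=\frac{\sqrt2}\varpi\int_0^c(D+r^2)^{-3/4}dr,\qquad
\xi\coloneqq\frac{1-\mu_1}4 .
\]
Since $I$ is convex on $[0,\sqrt D]$, we have
\begin{equation}\label{eq:mu}
0<\mu_2<\mu_1<c/2 .
\end{equation}
The values $s=c$ and $s=ic$ give the points
\[
P_1=\tfrac{1+i}4(1-\mu_1),\qquad P_2=\tfrac{1+i}4(1-i\mu_2).
\]
The points with $w\in\{\pm c,\pm ic\}$ are $i^kP_j$ and $i^kP_j+\theta$. By
\eqref{eq:mu}, none of them lies in the two strips
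\[
\Sigma\coloneqq\{\zeta_1\in\CC/\Z[i]:\dist(\Im\zeta_1,\tfrac12\Z)<\xi\}.
\]

We will use the following special case of Gaudron's theorem on linear forms in
logarithms.

\begin{theorem}[\cite{Gau05}]\label{thm:gaudron}
Let $G$ be an abelian variety over $\overline\Q$, with invariant one-forms
$\omega_1,\ldots,\omega_l$ over $\overline\Q$. Let $e$ be a tangent vector at
the origin whose exponential is an algebraic point. Then there is $C>0$ such
that every nonzero number $\sum k_j\omega_j(e)$, with $\bk\in\Z^l$, has modulus
at least $(2\abs\bk)^{-C}$.
\end{theorem}

\begin{lemma}\label{lem:limit}
The vector $\balpha^0\coloneqq(-\mu_1,-\mu_2)$ is Diophantine.
\end{lemma}

\begin{proof}
The points $P_1$ and $P_2$ are algebraic, and $\Z[i]$ acts on $E$. So $\mu_1$ and
$\mu_2$ are coordinates of algebraic points. By Theorem~\ref{thm:gaudron} for
$E^3$, it suffices to show that $1,\mu_1,\mu_2$ are independent over $\Q$.

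Suppose that $k_1\mu_1+k_2\mu_2\in\Z$, with $k_1,k_2\in\Z$. Then
$k_1P_1-ik_2P_2$ is torsion. Map $E$ to the curve $E'\colon B^2=A^3+DA$ by
$(A,B)=(y^2,yw)$. This is an isogeny followed by a translation of order two.
Let $Q_1$ and $Q_2$ be the images of $P_1$ and $-iP_2$. Then $k_1Q_1+k_2Q_2$ is
torsion, and
\[
Q_1=(2i,(1+i)c),\qquad Q_2=(y_2^2,icy_2),\qquad y_2^4=-(4+2c^2).
\]
Since $4m^2+2$ is not a square, $\abs{y_2}^2$ is irrational, and
$y_2\notin\Q(i)$. So some Galois automorphism over $\Q(i)$ sends $y_2$ to
$-y_2$. It fixes $Q_1$ and negates $Q_2$. Hence both $k_1Q_1$ and $k_2Q_2$ are
torsion.

Each $Q_j=(A,B)$ has $B\ne0$, and $A^2$ is a negative rational number. Scaling
the two coordinates by $B^2$ and $B^3$ turns $Q_j$ into a rational point
$(A',B')$ of the twist with coefficient $D'=DB^4\in\Q$. On such a curve, a
rational torsion point with $B'\ne0$ satisfies $A'^2=D'$
\cite[Proposition~X.6.1]{Sil09}. Here $A'^2/D'=A^2/D<0$. Thus $Q_1$ and $Q_2$
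have infinite order, and $k_1=k_2=0$.
\end{proof}

\subsection{Coordinates on the neck}

For small $(u,v)$, equation \eqref{eq:quartic} gives an isomorphism
\begin{equation}\label{eq:trivialize}
\varphi_{u,v}\colon E\longrightarrow E_{u,v},\qquad
(y,w)\longmapsto\Bigl(\bigl(\tfrac V{DU}\bigr)^{1/4}y,\
\bigl(\tfrac VD\bigr)^{1/2}w\Bigr).
\end{equation}
Write $x=\tan\pi\zeta_2$, so that $t=e^{2\pi i\zeta_2}$. Set
\[
L\coloneqq\frac1{2\pi}\log\frac1\lambda,\qquad
\vartheta\coloneqq\lambda e^{2\pi\abs{\Im\zeta_2}} .
\]
Then $\abs u,\abs v\leq\vartheta$, and $\vartheta<e^{-2\pi b}$ when
$\abs{\Im\zeta_2}<L-b$. For a large constant $b$, we obtain an open embedding
\[
\chi_\lambda\colon\CC/\Z[i]\times\{\zeta_2\in\CC/\Z:\abs{\Im\zeta_2}<L-b\}
\longrightarrow X_\lambda,\qquad
\zeta\longmapsto(x,\varphi_{u,v}(\zeta_1)).
\]
We normalize the holomorphic two-form by
\begin{equation}\label{eq:Omega}
\Omega=\frac{dy\wedge dx}{\pi\varpi(1+x^2)w},\qquad\text{so that}\quad
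\chi_\lambda^*\Omega=\Bigl(\frac D{UV}\Bigr)^{1/4}d\zeta_1\wedge d\zeta_2 .
\end{equation}

\begin{lemma}[Total volume]\label{lem:volume}
We have $\int_{X_\lambda}\Omega\wedge\overline\Omega=8L+O(1)$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
With local choices of roots, \eqref{eq:trivialize} applies wherever $UV\neq0$.
So the integral is $4\int\abs{D/UV}^{1/2}$, taken over $\zeta_2\in\CC/\Z$ with
Lebesgue measure. The regions $\abs t\geq1$ and $\abs t\leq1$ contribute
equally. By Lemma~\ref{lem:smooth}(i),
\[
UV/D=(1+O(\lambda))\prod_{k=1}^4(1-t/t_k)\qquad\text{for }\abs t\geq1 .
\]
In the variable $p=\lambda t/2$, the integral of $\abs{D/UV}^{1/2}$ over this
region is
\[
\frac{1+O(\lambda)}{4\pi^2}\int_{\abs p\geq\lambda/2}\
\prod_{k=1}^4\abs{1-p/p_k}^{-1/2}\,\frac{d\mathrm{Area}(p)}{\abs p^2}=L+O(1).
\qedhere
\]
\end{proof}

\begin{proposition}[The approximate rotation]\label{prop:neck}
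There is a holomorphic function $h$ on $\{\abs{\Im\zeta_1}<\xi\}/\Z$ such that
$j_\lambda(\zeta)\coloneqq\chi_\lambda(\zeta_1,\zeta_2+h(\zeta_1))$ has the
following properties. For every $0<a<\xi$, there is $b_0$ such that
$j_\lambda$ embeds $\cA_{(a,L-b_0)}$ in $X_\lambda$ whenever $L>b_0$. On this
biannulus the following hold, with constants depending only on $m$ and $a$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $T\circ j_\lambda=j_\lambda\circ F_\lambda$, where
\[
F_\lambda=\id+\balpha^0+O(\vartheta),\qquad
j_\lambda^*\Omega=(1+O(\vartheta))\,d\zeta_1\wedge d\zeta_2 .
\]
\item We have $j_\lambda(\T^2)=M_0$ and $S(M_0)=M_1$. Both $F_\lambda$ and
$j_\lambda^*\Omega$ are real on $\T^2$.
\item The images of $j_\lambda$ and $S\circ j_\lambda$ are disjoint, and they
avoid $\{z=0\}\cup\{z=\infty\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We compute the involutions in the chart $\chi_\lambda$, for $\zeta_1$ in a
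compact subset of $\Sigma$ and for small $\vartheta$.

The maps $\sigma_z$ and $\sigma_y$ fix $\zeta_2$. On each curve $E_{u,v}$ they
are involutions with rational quotient, so they have the form
$\zeta_1\mapsto\text{const}-\zeta_1$. The constants are holomorphic in $(u,v)$.
On $E$, the map $\sigma_y$ exchanges the two zeros $(1\pm i,c)$ of $z$. These
are $P_1$ and $-iP_1$, and their sum is $2\xi$. Hence
\[
\sigma_z(\zeta)=(\theta-\zeta_1,\zeta_2),\qquad
\sigma_y(\zeta)=(2\xi-\zeta_1+O(\vartheta),\zeta_2).
\]

Now regard \eqref{eq:fiber} as a quadratic equation in $t$. Its two roots
satisfy
\[
tt'=\frac{2cz+i(b_+z^2+b_-)}{2cz-i(b_+z^2+b_-)} .
\]
On $E$ we have $b_+z=w-c$ and $b_-/z=w+c$. So $z\neq0,\infty$ on $\Sigma$. The
numerator and the denominator restrict to $2z(c\pm iw)$. As forms of bidegree
$(2,2)$, they do not vanish on $\Sigma$, including at $y=\infty$. Their ratio
there is $-e^{-2i\psi}$, where
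\[
\psi(\zeta_1)\coloneqq\arctan\frac c{w(\zeta_1)} .
\]
We take the principal value on the two real circles, where $\abs{c/w}<1$. It
continues holomorphically to $\Sigma$, and
$\psi(\zeta_1+\theta)=-\psi(\zeta_1)$. The map $\sigma_x$ fixes $(y,z)$, and the
new values of $u$ and $v$ are again $O(\vartheta)$. Since $\varphi_{u,v}$ is a
holomorphic family of embeddings in $\PP^1\times\PP^1$, we get
\[
\sigma_x(\zeta)=\Bigl(\zeta_1,\ \frac12-\zeta_2-\frac{\psi(\zeta_1)}\pi\Bigr)
+O(\vartheta).
\]

The main terms of the three formulas preserve $\dist(\Im\zeta_1,\frac12\Z)$ and
change $\vartheta$ by bounded factors. So we may compose them. The map $S$ adds
$2\xi-\theta+O(\vartheta)$ to $\zeta_1$, and hence exchanges the two strips.
Since $4\xi-2\theta\equiv-\mu_1$ modulo $\Z[i]$, its square is
\[
T(\zeta)=\bigl(\zeta_1-\mu_1,\ \zeta_2+\Phi(\zeta_1)\bigr)+O(\vartheta),\qquad
\Phi(\zeta_1)=-\frac{\psi(\zeta_1+2\xi)+\psi(\zeta_1+4\xi)}\pi .
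\]
The mean of $\Phi$ on $\R/\Z$ is $-\mu_2$, because
\[
\int_0^1\psi\,d\zeta_1=\frac1\varpi\int_0^c\!\int_{\R}\frac{dy\,dr}{y^4+D+r^2}
=\frac\pi{\sqrt2\,\varpi}\int_0^c(D+r^2)^{-3/4}dr=\frac\pi2\mu_2 .
\]
By Lemma~\ref{lem:limit}, the equation
$h(\zeta_1-\mu_1)-h(\zeta_1)=\Phi(\zeta_1)+\mu_2$ has a Fourier series solution
that converges for $\abs{\Im\zeta_1}<\xi$. It is real on $\R$. Conjugating by
$(\zeta_1,\zeta_2+h(\zeta_1))$ and using \eqref{eq:Omega} gives (i).
Statements (ii) and (iii) follow, since $S$ is real and exchanges the strips,
and since $z\ne0,\infty$ on $\Sigma$.
\end{proof}

We now define the mean rotation vector of the family by
\[
\balpha(\lambda)\coloneqq\rot(F_\lambda,j_\lambda^*\Omega).
\]
It is a real-analytic map from an interval $(0,\lambda_0)$ to $\R^2$. Since
$\vartheta=\lambda$ on $\T^2$, it satisfies
\begin{equation}\label{eq:alphalimit}
\balpha(\lambda)=\balpha^0+O(\lambda).
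\end{equation}

\section{Small divisors at rational parameters}\label{sec:arith}

This section verifies the arithmetic hypothesis of Theorem~\ref{thm:kam}.

\begin{theorem}[Uniform small divisor bound]\label{thm:divisors}
There is $\gamma>0$ such that $\balpha(1/n)$ satisfies \eqref{eq:weakdio} for
all sufficiently large integers $n$. Each of these vectors is also Diophantine.
\end{theorem}

\subsection{Reduction to abelian integrals}

Let $Y_\lambda$ be the smooth projective curve $s^4=UV$. It is a cyclic cover
of $\PP^1_x$, totally ramified at eight points and unramified elsewhere. Its
genus is $9$. Put
\[
\eta\coloneqq\frac{dx}{(1+x^2)s},\qquad\iota(x,s)\coloneqq(x,-is).
\]
The form $\eta$ is holomorphic, and $\iota^*\eta=i\eta$. Its divisor is twice the
sum of the ramification points. A pole of a rational function of $x$ has order
at least four at such a point. Hence \emph{$\eta$ spans the $i$-eigenspace of
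$\iota^*$ on holomorphic one-forms.}

\begin{lemma}\label{lem:abelian}
There are classes $\Gamma_0,\Gamma_1,\Gamma_2\in H_1(Y_\lambda,\Z)$, locally
constant in $\lambda\in(0,\lambda_0)$, such that
\[
\alpha_k(\lambda)=\int_{\Gamma_k}\eta\Big/\int_{\Gamma_0}\eta\qquad\text{for }k=1,2 .
\]
The denominator is positive and bounded.
\end{lemma}

\begin{proof}
A surjective morphism of smooth projective surfaces is surjective on rational
homology. So pullback by a dominant rational map does not change the $\Q$-span
of the periods of a holomorphic two-form. Let $\widetilde Y\to Y_\lambda$ be a
finite cover on which $U^{1/4}$ and $V^{1/4}$ are defined. Then
\eqref{eq:trivialize} gives a dominant map
$E\times\widetilde Y\dashrightarrow X_\lambda$. The pullback of $\Omega$ agrees
with the pullback of $\pi^{-1}D^{1/4}d\zeta_1\wedge\eta$ from
$E\times Y_\lambda$. The periods of $d\zeta_1$ form $\Z[i]$, and the periods of
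$\eta$ are stable under multiplication by $i$. By the K\"unneth formula, every
period of $\Omega$ is therefore $\pi^{-1}D^{1/4}\int_\Gamma\eta$ for some
$\Gamma\in H_1(Y_\lambda,\Q)$.

For the period over $M_0$, we can take the real oval $\Gamma_0=\{s>0\}$.
Proposition~\ref{prop:period} now gives the formula for each $\lambda$, with
rational classes $\Gamma_1,\Gamma_2$. There are only countably many such pairs,
so one pair works for uncountably many $\lambda$. By analyticity it works for
all $\lambda$. Finally, multiply the three classes by a common denominator.
\end{proof}

\subsection{Lower bounds for periods}

For a complex abelian variety $G$, write $t_G$ for its Lie algebra and
$\Lambda_G\subset t_G$ for its period lattice. An ample line bundle on $G$ gives
a Hermitian norm $\norm\cdot$ on $t_G$, namely that of its Riemann form. It also
gives a degree $\deg B$ to each abelian subvariety $B$.

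Let $\mathcal G$ be an abelian variety of dimension $g$ over $\Q(\lambda)$.
Polarize it by the fourth power $\mathcal L$ of a symmetric ample line bundle.
Fix a basis $\omega_1,\ldots,\omega_g$ of its invariant one-forms. Its fibers
form a smooth family over a punctured disk around $\lambda=0$. By the Schwarz
lemma, the period map to Siegel space is Lipschitz for the hyperbolic metric.
The hyperbolic distance from a fixed small $\lambda_*>0$ to $1/n$ is
$O(\log\log n)$. So every homology class $\Gamma$, transported along the
positive axis, satisfies
\begin{equation}\label{eq:norms}
(\log n)^{-C}\norm\Gamma_{\lambda_*}\leq\norm\Gamma_{1/n}\leq
(\log n)^{C}\norm\Gamma_{\lambda_*}\qquad\text{for large }n .
\end{equation}

\begin{theorem}[Periods in a family]\label{thm:baker}
There is $\kappa>0$ such that the following holds for all large $n$. Let $G$ be
the fiber of $\mathcal G$ at $1/n$. Let $u\in\Lambda_G$ and
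$\bk\in\Z^g\setminus\{0\}$. Put
\[
\omega=\sum k_j\omega_j,\qquad H=\log n+\log\abs\bk+\norm u .
\]
If $\abs{\omega(u)}\leq\exp(-H^\kappa)$, then there is an abelian subvariety
$B\subset G$ with $u\in t_B\subset\ker\omega$ and $\deg B\leq H^\kappa$.
\end{theorem}

This statement belongs to the theory developed in \cite{PW88,MW93,Gau06,BG19},
and we claim no novelty for it. A proof of this exact form is given in
Appendix~\ref{app:baker}.

\begin{proof}[Proof of Theorem~\ref{thm:divisors}]
Write $\balpha=\balpha(1/n)$. For $\bk=(k_0,k_1,k_2)\in\Z^3\setminus\{0\}$, put
$\ell(\bk)=k_0+k_1\alpha_1+k_2\alpha_2$.

\noindent\textbf{Step 1: low frequencies.}
By Lemma~\ref{lem:limit} and \eqref{eq:alphalimit}, there are
$\gamma_0,\tau>0$ with
$\abs{\ell(\bk)}\geq2\gamma_0\abs\bk^{-\tau}-C\abs\bk/n$. For large $n$, this
gives
\begin{equation}\label{eq:low}
\abs{\ell(\bk)}\geq\gamma_0\abs\bk^{-\tau}\qquad
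\text{for }\abs\bk\leq n^{1/(\tau+2)} .
\end{equation}

For the remaining frequencies, we use Theorem~\ref{thm:baker} for the cube of
the Jacobian $J$ of $Y_\lambda$. We polarize $J^3$ by a multiple of the product
of the canonical polarizations. Then $\iota$ acts diagonally as an isometry.
Complete the three pullbacks $\eta_0,\eta_1,\eta_2$ of $\eta$ to a basis of
invariant forms. Put $\omega_{\bk}=\sum k_a\eta_a$ and
$\bGamma=(\Gamma_0,\Gamma_1,\Gamma_2)$. Then
\[
\omega_{\bk}(\bGamma)=\ell(\bk)\int_{\Gamma_0}\eta .
\]
By \eqref{eq:norms}, the quantity $H$ attached to $\bGamma$ and $\bk$ satisfies
\begin{equation}\label{eq:H}
H\leq(\log\abs\bk)^C\qquad\text{for }\abs\bk>n^{1/(\tau+2)} .
\end{equation}

\noindent\textbf{Step 2: there is no resonance.}
Suppose that $\ell(\bk)=0$, and choose such a $\bk\ne0$ with $\abs\bk$ minimal.
By \eqref{eq:low}, it lies in the range of \eqref{eq:H}.
Theorem~\ref{thm:baker} gives $B\subset J^3$ with
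$\bGamma\in t_B\subset\ker\omega_{\bk}$ and $\deg B\leq H^\kappa$.

The norm endomorphism $N_B$ of $J^3$ is the orthogonal projection onto $t_B$,
multiplied by a positive integer at most $\deg B$ \cite[Section~5.3]{BL04}. Put
\[
\Pi=\sum_{j=0}^3\iota^jN_B\,\iota^{-j}.
\]
This is a sum of positive semidefinite operators, so its image is
$\sum_j\iota^jt_B$. The image contains $\bGamma$ and lies in
$\ker\omega_{\bk}$. The entries $\Pi_{ab}\in\operatorname{End}(J)$ commute with
$\iota$. Since $\eta$ spans an eigenspace, $\Pi_{ab}^*\eta=\nu_{ab}\eta$ for
some scalars $\nu_{ab}$. Each $\nu_{ab}$ is an eigenvalue of $\Pi_{ab}$ on
$\Lambda_J\simeq\Z^{18}$. It is thus an algebraic integer of degree at most
$18$, and its conjugates have modulus at most $4\deg B$.

For $\bk'\in\Z^3$, the condition $\omega_{\bk'}\circ\Pi=0$ reads
$\sum_ak'_a\nu_{ab}=0$ for all $b$. Multiply these equations by the monomials of
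degree less than $18$ in each $\nu_{ab}$, and take traces to $\Q$. This gives an
equivalent system with integer coefficients of size at most $H^C$. It has the
nonzero solution $\bk$. By Cramer's rule, it has a nonzero integer solution with
$\abs{\bk'}\leq H^C$. Since $\bGamma$ is in the image of $\Pi$, we get
$\ell(\bk')=0$. By \eqref{eq:H}, we have $\abs{\bk'}<\abs\bk$ for large $n$.
This contradicts minimality.

\noindent\textbf{Step 3: high frequencies.}
By Step~2, the vector $\bGamma$ lies in no hyperplane $\ker\omega_{\bk}$. So
Theorem~\ref{thm:baker} and \eqref{eq:H} give
\[
\abs{\ell(\bk)}\geq\exp\bigl(-(\log\abs\bk)^C\bigr)\qquad
\text{for }\abs\bk>n^{1/(\tau+2)} .
\]
The constants here and in \eqref{eq:low} do not depend on $n$. Taking $-k_0$ to
be the integer nearest to $k_1\alpha_1+k_2\alpha_2$ gives \eqref{eq:weakdio}
with a uniform $\gamma$. Finally, Step~2 and Theorem~\ref{thm:gaudron} for
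$J^3$ show that each $\balpha(1/n)$ is Diophantine.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Large Herman rings over the rationals}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Let $\lambda=1/n$. The surface and the involutions are defined over $\Q$.
Lemma~\ref{lem:smooth} and Proposition~\ref{prop:entropy} give smoothness and
the entropy.

By \eqref{eq:mu}, we have $4\xi>1-c/2$. Choose $0<\delta<a<\xi$ with
$4(a-\delta)>1-c/2$. Take $\gamma$ from Theorem~\ref{thm:divisors}. Let
$\varepsilon_*$ be the threshold of Theorem~\ref{thm:kam} for $\gamma$,
$\delta$, and $K=2$. Let $\omega$ be $j_\lambda^*\Omega$, rescaled to have
integral one over $\T^2$.

On $\cA_{(a,L-b)}$ we have $\vartheta<e^{-2\pi b}$. By
Proposition~\ref{prop:neck} and \eqref{eq:alphalimit}, we can fix $b\geq b_0$
such that $F_\lambda$, $\omega$, and $\balpha=\balpha(1/n)$ satisfy the
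hypotheses of Theorem~\ref{thm:kam} on this biannulus for all large $n$. Let
$\Psi$ be the resulting conjugacy. Set
\[
W_0\coloneqq j_\lambda\circ\Psi\bigl(\cA_{(a-\delta,\,L-b-\delta)}\bigr),\qquad
W_1\coloneqq S(W_0).
\]
Since $S$ commutes with $T$, both sets are Herman rings with rotation vector
$\balpha$. They are disjoint by Proposition~\ref{prop:neck}(iii). Since
$\Psi(\T^2)=\T^2$, the two conjugacies map $\T^2$ onto $M_0$ and $M_1$.

We have $\int_{\T^2}j_\lambda^*\Omega=1+O(\lambda)$. So
\eqref{eq:ringvolume} and Lemma~\ref{lem:volume} give
\[
\vol_X(W_0\cup W_1)=\frac{32(a-\delta)(L-b-\delta)(1+O(\lambda))}{8L+O(1)}
\longrightarrow4(a-\delta)>1-\frac1{2m}
\]
as $n\to\infty$. This proves Theorem~\ref{thm:B}. Taking $m$ large proves
Theorem~\ref{thm:A}.
\end{proof}

\subsection{Deformations and the Picard number}

By the local Torelli theorem, the base of the universal deformation of a K3
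surface $X$ is a neighborhood of $[\Omega]$ in the period quadric
\cite[Chapter~6]{Huy16}. Let $N\subset\NS(X)_\Q$ be a subspace of signature
$(1,\dim N-1)$. Write $\Def(X,N)$ for the smooth germ on which
$\Omega_s\perp N$. The surfaces $X_s$ over it are projective.

\begin{proposition}[Deformation of Herman rings]\label{prop:deform}
For $s\in\Def(X,N)$, let $S_s$ be an automorphism of $X_s$ that negates
$\Omega_s$, and write $S=S_0$. Suppose that $S^2$ has a Herman ring $W$, with
Diophantine rotation vector $\balpha$, such that $W\cap S(W)=\varnothing$.
Suppose also that $(s,p)\mapsto S_s(p)$ is holomorphic near $W\cup S(W)$ in the
total space.

Let $\dim N\leq\rho\leq18$. Then there are parameters $s\to0$ with
$\rho(X_s)=\rho$ such that $S_s^2$ has a Herman ring $W_s$ with rotation vector
$\balpha$. Moreover, $W_s\cap S_s(W_s)=\varnothing$ and
$\vol_{X_s}(W_s)\to\vol_X(W)$.
\end{proposition}

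\begin{proof}
Write $W=j(\cA_{\br})$, and fix a small $\delta>0$. Since $W$ is Stein, it has a
neighborhood in the total space that retracts holomorphically onto it
\cite{Siu76}. The retraction and the projection to the base give product
coordinates near each compact subset of $W$. So $j$ extends to a holomorphic
family of embeddings $j_s\colon\cA_{\br-\delta}\to X_s$. The maps
$F_s=j_s^{-1}\circ S_s^2\circ j_s$ tend uniformly to $R_{\balpha}$ on
$\cA_{\br-2\delta}$. Normalize $\Omega_s$ by $\int_{\T^2}j_s^*\Omega_s=1$.

The vector $\rot(F_s,j_s^*\Omega_s)$ is holomorphic in $s$. By
Proposition~\ref{prop:period}, its entries are periods for every $s$. By
Baire's theorem and analytic continuation, the homology classes can be chosen
independently of $s$. We obtain a linear map $\ell\colon N^\perp\to\Q^3$, where
$N^\perp\subset H^2(X,\Q)$, such that
\[
\ell(\Omega_s)=\bigl(1,\rot(F_s,j_s^*\Omega_s)\bigr).
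\]
The entries of $\ell(\Omega_0)=(1,\balpha)$ are real and independent over $\Q$.
Hence $\ell$ is onto, $\ker\ell$ has dimension $19-\dim N$, and
$\Im\Omega_0\in(\ker\ell)_\R$.

Choose a rational section $\sigma$ of $\ell$ such that
$e_1\coloneqq\sigma(1,\balpha)$ is close to $\Re\Omega_0$. This is possible
because we may add any vector of $\ker\ell$ to $\sigma(1,0,0)$. Next, choose a
rational subspace $N'\subset\ker\ell$ of dimension $19-\rho\geq1$ that passes
close to $\Im\Omega_0$. Choose $e_2\in N'_\R$ close to $\Im\Omega_0$, outside
the real span of every proper rational subspace of $N'$.

For some $\tau$ close to $i$, the vector $e_1+\tau e_2$ is isotropic. It equals
$\Omega_s$ for some small $s\in\Def(X,N)$. The smallest rational subspace whose
complexification contains it is $\sigma(\Q^3)\oplus N'$, of dimension $22-\rho$.
Thus $\rho(X_s)=\rho$. Also $\ell(\Omega_s)=(1,\balpha)$. So
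Theorem~\ref{thm:kam} applies to $F_s$ once $s$ is small enough. It gives a
Herman ring $W_s\simeq\cA_{\br-3\delta}$ inside $j_s(\cA_{\br-2\delta})$. The
latter set is disjoint from its image under $S_s$ for small $s$. The statement
on volumes follows from \eqref{eq:ringvolume} on letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
If $\rho(X)=1$, every automorphism fixes an ample class and has entropy zero. On
a projective K3 surface, some iterate of a given automorphism preserves
$\Omega$ \cite[Chapter~15]{Huy16}. A Herman ring is also a Herman ring of that
iterate. So Corollary~\ref{cor:period} gives $\rho(X)\leq18$.

For the converse, start from Theorem~\ref{thm:B} with $1/(2m)<\varepsilon$. We
deform twice.

First take $N=\langle H_x,H_y,H_z\rangle$. These three elliptic pencils have
$h^1=0$, so their sections extend over $\Def(X,N)$. The surfaces $X_s$ therefore
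form a family of smooth $(2,2,2)$ surfaces. Let $S_s$ be the composition of
their three involutions. Each involution depends holomorphically on $s$ away
from the curves contracted by its projection. On $X$, the projection forgetting
$z$ is finite. The other contracted curves lie in $\{z=0\}\cup\{z=\infty\}$,
which is preserved by $\sigma_x$ and $\sigma_y$. By
Proposition~\ref{prop:neck}(iii), this set misses $W_0\cup W_1=S(W_0\cup W_1)$.
Hence $S_s$ is holomorphic in $s$ near $W_0\cup W_1$.
Proposition~\ref{prop:deform} gives a $(2,2,2)$ surface $X'$ of Picard number
$3$, on which $S^2$ has disjoint Herman rings $W'$ and $S(W')$ of total volume
greater than $1-\varepsilon$.

On $X'$, a contracted line in the $x$-direction would have class
$(H_y+H_z-H_x)/4$, whose square is $-1/4$. So there is none, and the same holds
in the other directions. It follows that
$\sigma_x^*H_x=-H_x+2H_y+2H_z$, and symmetrically. The characteristic polynomial
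of $S^*$ on $\NS(X')$ is then $(t+1)(t^2-18t+1)$. On the transcendental lattice,
$S^*=-1$, since $S^*\Omega=-\Omega$.

Now take $N$ to be the rational plane belonging to the factor $t^2-18t+1$. It
has signature $(1,1)$, and $S^*=-1$ on $N^\perp$. So the action of $S$ on the
universal deformation fixes $\Def(X',N)$ pointwise. This gives a holomorphic
family of automorphisms $S_s$, all of entropy $\log(9+4\sqrt5)$. A second
application of Proposition~\ref{prop:deform} yields every Picard number from $2$
to $18$.
\end{proof}

\section{A question on metric entropy}\label{sec:question}

It is conjectured that $h_{\vol_X}(T)>0$ for every positive-entropy
automorphism of a projective K3 surface \cite[Conjecture~7.1]{Tos21}. Our
examples do not decide this. They do exclude any positive lower bound that
depends only on the topological entropy.

\begin{corollary}
The automorphisms of Theorem~\ref{thm:B} satisfy
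$h_{\vol_X}(T)\leq h_{\mathrm{top}}(T)/(2m)$.
\end{corollary}

\begin{proof}
Metric entropy is affine in the measure. It vanishes on $W_0\cup W_1$. On the
complement, apply the variational principle to the normalized volume.
\end{proof}

By Theorem~\ref{thm:A}, the supremum of the volumes of the Fatou sets is one. We
do not know whether it is attained.

\begin{question}
Can a positive-entropy automorphism of a projective K3 surface have a Fatou set
of full volume?
\end{question}

Such an automorphism would be a counterexample to the conjecture above.

\appendix
\section{Periods in a family of abelian varieties}\label{app:baker}

We prove Theorem~\ref{thm:baker} by Baker's method. The use of division points
follows Masser--W\"ustholz \cite{MW93}. The choice of the degree by means of an
extremal subgroup follows Philippon--Waldschmidt \cite{PW88}.

The letters $D,T,W,w$ have new meanings in this appendix. Put $W=\ker\omega$.
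Constants $C$ depend only on $\mathcal G$, $\mathcal L$, and the $\omega_j$. We
take $n$, and hence $H$, large compared with them. We may assume that $k_g\ne0$.

\medskip
\noindent\textbf{Step 1: estimates in the family.}
The bundle $\mathcal L$ gives a projectively normal embedding of $\mathcal G$,
with homogeneous coordinates $X_0,\ldots,X_N$. Let
$\partial_1,\ldots,\partial_g$ be the invariant vector fields dual to the
$\omega_j$. Any fixed finite set of identities over $\Q(\lambda)$ specializes at
$1/n$, and the numerators and denominators of the resulting coefficients are at
most $n^C$. We use this three times.

First, the addition law of $G$ is given by formulas of bounded degree.

Second, each $\partial_a(X_i/X_j)$ is a polynomial of bounded degree in the
$X_l/X_j$, with coefficients as above. So the Fubini--Study length of
$\partial_a$ is at most $n^C$ everywhere. The Riemann form is a constant multiple
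of the average of the Fubini--Study form. Hence $\norm{\partial_a}\leq n^C$.

Third, duplication is given by quartic forms without a common zero on
$\mathcal G$. Together with a Nullstellensatz identity, they give
$\abs{h(2q)-4h(q)}\leq C\log n$ for the absolute logarithmic Weil height. Thus
torsion points have height at most $C\log n$. Let
$\Theta=(\theta_0,\ldots,\theta_N)$ be the canonical theta functions lifting the
embedding. Scale them so that the quartic forms send $\Theta(z)$ to
$\Theta(2z)$. The periodic function
$\psi(z)=\log\max_j\abs{\theta_j(z)}-\frac\pi2\norm z^2$ then satisfies
$\abs{\psi(2z)-4\psi(z)}\leq C\log n$. Therefore
\begin{equation}\label{eq:theta}
\Bigl|\log\max_j\abs{\theta_j(z)}-\frac\pi2\norm z^2\Bigr|\leq C\log n
\qquad\text{for }z\in t_G .
\end{equation}

\medskip
\noindent\textbf{Step 2: the auxiliary polynomial.}
Set
\[
Z=\lceil H^{4g^2+2}\rceil,\qquad R=Z\lceil H^3\rceil,\qquad
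\mu=\min_{t_B\subset W}R^{\codim B-1}\deg B .
\]
The minimum is over abelian subvarieties, including $B=0$. So
$1\leq\mu\leq R^{g-1}$. Put $D=2(3g)^g\mu$ and $T=RD$. All these integers are
at most $H^C$.

Let $B_0$ attain the minimum, and let $r$ be its codimension. We count the
conditions for a section of $\mathcal L^D$ to vanish on $B_0$ together with its
derivatives along $W$ of order at most $2gT$. Only derivatives along a
complement of $t_{B_0}$ in $W$ matter, and this complement has dimension $r-1$.
Once the lower derivatives vanish, each new one is a section of
$\mathcal L^D|_{B_0}$. So the number of independent conditions is at most
\[
(3gT)^{r-1}D^{g-r}\deg B_0\leq(3g)^g\mu D^{g-1}=\tfrac12D^g
\leq\tfrac12h^0(G,\mathcal L^D).
\]
The same bound holds, a fortiori, for these conditions at the origin alone.

The vectors $k_g\partial_a-k_a\partial_g$, for $a<g$, form a basis of $W$. Write
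$\partial^\tau$ for the monomials in them. Choose monomials of degree $D$ in the
$X_i$ that form a basis of $H^0(G,\mathcal L^D)$. By Step~1, the conditions at
the origin are linear equations with integer coefficients of size at most
$e^{CTH}$. Siegel's lemma gives a form $P$ of degree $D$, nonzero on $G$, that
satisfies them and has integer coefficients of size at most $e^{CTH}$.

Put $F=P\circ\Theta$. Its derivatives along $W$ of order at most $2gT$ vanish at
every point of $\Z u$. By \eqref{eq:theta},
\begin{equation}\label{eq:growth}
\log\abs{F(z)}\leq CTH+CDZ^2H^2\leq CTZ/H\qquad\text{for }\norm z\leq12ZH .
\end{equation}
By Cauchy's estimates, a bound of the same form holds for $\norm z\leq11ZH$ for
all derivatives of order at most $2gT+1$ along vectors of norm at most $e^{CH}$.

\medskip
\noindent\textbf{Step 3: extrapolation to division points.}
Set
\[
\Sigma=\{\exp(ju/p):j\in\Z,\ p\leq H^2\text{ prime}\}.
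\]
Let $q$ be a sum of $g$ points of $\Sigma$, and write $q=\exp(xu)$ with
$x\in[0,1]$. We claim that $\partial^\tau F(xu)=0$ for $\abs\tau\leq gT$.
Suppose not, and take a counterexample with $\abs\tau$ minimal.

The point $q$ has order at most $H^{2g}$, and hence degree at most $H^{4g^2}$
over $\Q$. Choose $j$ with $\abs{\theta_j(xu)}$ maximal. By minimality of
$\abs\tau$,
\[
\partial^\tau F(xu)/\theta_j(xu)^D=\partial^\tau(P/X_j^D)(q).
\]
By Step~1, this algebraic number has height at most $CTH$. Liouville's
inequality and \eqref{eq:theta} give
\begin{equation}\label{eq:liouville}
\log\abs{\partial^\tau F(xu)}\geq-CTH^{4g^2+1}\geq-CTZ/H .
\end{equation}

For an upper bound, put $w=u-\omega(u)\partial_g/k_g$. Then $w\in W$ and
$\norm{w-u}\leq n^C\abs{\omega(u)}$. Define $f(z)=\partial^\tau F(zw)$ for
$z\in\CC$. The mean value inequality shows that $f(x)-\partial^\tau F(xu)$ has
modulus at most $\abs{\omega(u)}e^{CTZ}$. The same bound holds for
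$f^{(\nu)}(s)$, for $\nu<T$ and $s=2,\ldots,Z+1$, because the corresponding
derivatives of $F$ vanish at $su$.

Let $Q(z)=\prod_{s=2}^{Z+1}(z-s)^T$. Apply the residue theorem to
\[
\frac{Q(x)f(z)}{Q(z)(z-x)}
\]
on the circle $\abs z=10Z$, where $\abs{Q(x)/Q(z)}\leq4^{-TZ}$. The residue at
$s$ depends only on the Taylor polynomial of $f$ at $s$ of degree $T-1$. We
estimate it on the circle $\abs{z-s}=1/2$, where
$\abs{Q(x)/Q(z)}\leq(2Z+2)^{TZ}$. With \eqref{eq:growth}, this gives
\[
\abs{\partial^\tau F(xu)}\leq4^{-TZ}e^{CTZ/H}+\abs{\omega(u)}e^{CTZ\log Z}.
\]
We have $TZ\log Z\leq H^C$. So the right side is at most $e^{-TZ}$ if $\kappa$
is large. This contradicts \eqref{eq:liouville} and proves the claim.

\medskip
\noindent\textbf{Step 4: the zero estimate.}
The form $P$ has degree $D$, is nonzero on $G$, and vanishes to order $gT+1$
along $W$ at every sum of $g$ points of $\Sigma$. Under these hypotheses,
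Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{Phi86} gives an abelian
subvariety $B\ne G$ with
\[
T^{\dim W/(W\cap t_B)}\cdot\#\bigl((\Sigma+B)/B\bigr)\cdot\deg B\leq CD^{\codim B}.
\]
The constant depends only on $g$, $\deg G$, and the degrees of the addition
formulas. If $t_B\not\subset W$, the exponent of $T$ is $\codim B$. This gives
$R\leq C$, which is false. So $t_B\subset W$, and
\[
\#\bigl((\Sigma+B)/B\bigr)\cdot R^{\codim B-1}\deg B\leq C\mu .
\]
It follows that $\deg B\leq H^C$. By the definition of $\mu$, it also follows
that $\#((\Sigma+B)/B)\leq C$.

It remains to show that $u\in t_B$. For every prime $p$ with $C<p\leq H^2$, the
last bound forces $\exp(u/p)\in B$. So the class of $u$ in the free abelian
group $\Lambda_G/\Lambda_B$ is divisible by the product $M$ of these primes. We
have $M\geq e^{H^2/2}$ by the prime number theorem. Write $u\equiv Mu'$ modulo
$\Lambda_B$, with $u'\in\Lambda_G$.

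The lattice $\Lambda_B$ has covolume at most $\deg B$. If $u\notin t_B$, then
$\Lambda_B\oplus\Z u'$ has covolume at most $\norm u\deg B/M$ in its real span.
By Minkowski's theorem, it contains a nonzero vector of norm at most
$e^{-H^2/C}$. But \eqref{eq:norms} shows that all nonzero periods have norm at
least $H^{-C}$. Hence $u\in t_B$. This completes the proof of
Theorem~\ref{thm:baker}.\qed

\end{document}
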